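# Equisingularity from topology for non-isolated hypersurface singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a topologically trivial family of reduced hypersurfaces with at most one-dimensional singular locus is equimultiple. This settles Zariski's multiplicity question for all topologically trivial families of reduced surfaces in $\mathbb C^3$. The key step is a proof of Fernández de Bobadilla's conjecture that a critical curve with constant vanishing cohomology is smooth. We also prove Lê's conjecture in every dimension: an injective holomorphic germ $(\mathbb C^d,0)\to(\mathbb C^{d+1},0)$ has corank at most one.

## 1. Introduction

Eyral and Oka [EO] give conditions on Newton boundaries under which a family with non-isolated singularities has constant Milnor fibration. Behind such criteria lies the converse question: what does constant topology force analytically? We answer three long-standing forms of this question.

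### Multiplicity in families

Let $f_t(z)=F(z,t)$, where $F$ is holomorphic near $0\in\mathbb C^N\times\mathbb C$ and $F(0,t)=0$. The family is *topologically trivial* if a homeomorphism germ $\Phi(z,t)=(\Phi_t(z),t)$, with $\Phi_t(0)=0$, carries $V(f_0)\times\mathbb C$ onto $V(F)$. We write $\Sigma(f)$ for the critical locus of $f$.

Zariski asked whether the embedded topological type of a hypersurface determines its multiplicity. For arbitrary pairs of germs, counterexamples have recently been given [O]. For families of isolated singularities the answer is positive, by Fernández de Bobadilla and Pełka [BP]. Massey [M3] deduced the case of non-isolated families with constant Lê numbers.

Lê numbers are not topological invariants, however. Fernández de Bobadilla [B2] constructed topologically trivial families in which the multiplicity of the critical curve jumps, and suggested that such families leave more room for a counterexample.

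**Theorem A.** *Let $f_t$ be a holomorphic family of reduced germs on $(\mathbb C^N,0)$, $N\ge3$, with $\dim\Sigma(f_0)\le1$. Suppose that either*

*(a) the family is topologically trivial, or*

*(b) $\Sigma(f_0)$ is irreducible and all the germs $(V(f_t),0)$ have the same embedded topological type.*

*Then $\operatorname{mult}_0f_t$ is constant for small $t$. In particular, every topologically trivial family of reduced surface germs in $\mathbb C^3$ is equimultiple.*

### Bobadilla's conjecture

Suppose that $\Sigma(f)$ is a curve, with branches $\Sigma_i$ and transversal Milnor numbers $\mu_i$. Let $M$ be the Milnor fibre at $0$, and put
$$e(f)=b_{N-1}(M)-b_{N-2}(M),\qquad \beta(f)=e(f)+\sum_i\mu_i .$$

**Theorem B.** *Let $N\ge3$. If $\beta(f)=0$, then $\Sigma(f)$ is a single smooth branch. Moreover, for a general linear form $x$, the slices $f|_{x=t}$ form a $\mu$-constant family.*

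This is Conjecture C of [B2], in the more general form of Massey's Beta Conjecture [M2]. Special cases were proved by Hepler and Massey [HM].

### Lê's conjecture

**Theorem C.** *Every injective holomorphic germ $n:(\mathbb C^d,0)\to(\mathbb C^{d+1},0)$ has $\operatorname{rank}dn_0\ge d-1$. Its image is the total space of an equisingular family of irreducible plane curve germs.*

For $d=2$ this is Lê's conjecture, recorded in 1982. By Mumford's theorem, it describes all surface germs in $\mathbb C^3$ whose link is homeomorphic to $S^3$. The question in all dimensions, and an attempt on it by Némethi, are discussed in [KM].

The surface case was proved for cyclic covers [LP] and for images containing a smooth curve [B1]. The rank bound was proved for reflection maps in [PS]. Recently Portilla Cuadrado [PC] excluded counterexamples with $d=2$ of order at least five, using knot Floer homology. He also announces there that the remaining cases with $d=2$ will be settled in a sequel.

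I have not seen that sequel and claim no priority for $d=2$. Our proof of that case is independent of [PC] and rests on an exact formula, Theorem 5.1. To my knowledge, Theorems A and B, that formula, and Theorem C for $d\ge3$ are new. We do not settle Zariski's question for families whose singular locus has dimension at least two.

## 2. Standard facts

Cohomology has rational coefficients. For a curve cycle $C$ and a function $g$, we write $(C\cdot g)$ for their intersection number at $0$. In (F1) and (F2), $N\ge3$ and $\dim\Sigma(f)=1$.

**(F1)** [Si, M2] The reduced cohomology of $M$ lies in degrees $N-2$ and $N-1$. The Milnor fibre $M_i$ at a general point of $\Sigma_i$ is homotopy equivalent to a bouquet of $\mu_i$ spheres of dimension $N-2$. The restriction
$$H^{N-2}(M)\to\bigoplus_iH^{N-2}(M_i)$$
is injective and commutes with monodromy. Hence $\beta(f)\ge0$, with equality exactly when this map is bijective and $H^{N-1}(M)=0$.

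**(F2)** [M1; HM, §2] Let $x=z_1$ be a coordinate such that $f|_{x=0}$ has an isolated critical point. As cycles,
$$V(f_{z_2},\dots,f_{z_N})=\Gamma+\sum_i\mu_i\Sigma_i,$$
where the polar curve $\Gamma$ meets $V(f)$ and $V(f_x)$ at most at $0$. Put $\lambda^0=(\Gamma\cdot f_x)$ and $\lambda^1=\sum\mu_i(\Sigma_i\cdot x)$. Then
$$e(f)=\lambda^0-\lambda^1=(\Gamma\cdot f)-\mu(f|_{x=0}).\tag{2.1}$$
In particular,
$$\lambda^0=\beta(f)+\sum_i\mu_i\big((\Sigma_i\cdot x)-1\big).\tag{2.2}$$
For all large $K$ we have the Lê–Iomdin formula
$$\mu(f+x^K)=e(f)+K\lambda^1.\tag{2.3}$$

**(F3)** [A] At any critical point, the Lefschetz number of the monodromy is zero. In particular, the Milnor fibre there is not acyclic.

**(F4)** [L1; M1, Ch. 0] Reduced germs with the same embedded topological type have homotopy equivalent Milnor fibres.

**(F5)** [BP] A holomorphic family of isolated hypersurface singularities with constant Milnor number has constant multiplicity.

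## 3. Proof of Theorem B

A suitable lowest Hodge piece of the vanishing cycles is generated by one element. When $\beta=0$, we show that it needs at least $\operatorname{mult}_0\Sigma(f)$ generators. The argument is modelled on Kawamata's normality theorem for minimal log canonical centres and its analogue for minimal exponents [SY].

Assume $\beta(f)=0$ and put $\Sigma=\Sigma(f)$.

**Step 1: the vanishing cycles are constant.** By (F1) and (F3), the monodromy has trace $(-1)^{N-1}$ on $H^{N-2}(M)$ and on each $H^{N-2}(M_i)$. The first space is the direct sum of the others, so $\Sigma$ has one branch.

Let $\nu:\Delta\to\Sigma$ be its normalization by a disc. By (F1), the perverse sheaf of vanishing cycles is
$$P\cong\nu_*\mathbb Q_\Delta^{\mu_1}[1].$$
This is a direct sum of copies of the simple perverse sheaf $\nu_*\mathbb Q_\Delta[1]$. Every subquotient of $P$ therefore has the same form.

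**Step 2: a cyclic Hodge piece.** Let $\mathcal B=\bigoplus_{j\ge0}\mathcal O\,\partial_\tau^j\delta$ be the direct image of $\mathcal O=\mathcal O_{\mathbb C^N}$ under the graph embedding of $f$. It has the filtration $F_p\mathcal B=\bigoplus_{j\le p}\mathcal O\,\partial_\tau^j\delta$. Let $V$ be the decreasing Kashiwara–Malgrange filtration, normalized so that $\partial_\tau\tau-\alpha$ is nilpotent on $\operatorname{gr}_V^\alpha\mathcal B$. We use the following standard facts [S1, MP].

- We have $\delta\in V^{>0}$ and $\partial_\tau V^\alpha\subset V^{\alpha-1}$.
- The $\mathcal D$-module $\bigoplus_{0\le\alpha<1}\operatorname{gr}_V^\alpha\mathcal B$ corresponds to $P\otimes\mathbb C$. Its summands are the eigenspaces of the semisimple part $T_s$ of the monodromy.
- Let $W$ be the monodromy weight filtration. With the filtration induced by $F$, up to a shift, the modules $\operatorname{gr}^W_k\operatorname{gr}_V^0\mathcal B$ and $\bigoplus_{0<\alpha<1}\operatorname{gr}^W_k\operatorname{gr}_V^\alpha\mathcal B$ underlie polarizable Hodge modules, on which $T_s$ acts.

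Work with stalks at $0$. Since $P\ne0$, we have $\mathcal B\ne V^1$. Let $p\ge0$ be the least integer with $\partial_\tau^p\delta\notin V^1$. Then $F_{p-1}\mathcal B\subset V^1$ and $\partial_\tau^p\delta\in V^0$. So $\partial_\tau^p\delta$ has a nonzero class $\sigma\in\operatorname{gr}_V^\alpha\mathcal B$ for some $\alpha\in[0,1)$, and
$$F_{p-1}\operatorname{gr}_V^\alpha\mathcal B=0,\qquad F_p\operatorname{gr}_V^\alpha\mathcal B=\mathcal O\sigma .$$

Take $k$ minimal with $\sigma\in W_k$, and put $\mathcal N=\operatorname{gr}^W_k\operatorname{gr}_V^\alpha\mathcal B$. The lowest nonzero Hodge piece of $\mathcal N$ is generated over $\mathcal O$ by the class of $\sigma$.

**Step 3: counting generators.** The filtered module $\mathcal N$ is a $T_s$-eigenspace of a polarizable Hodge module $H$ whose perverse sheaf is a subquotient of $P$. By Step 1, $H$ has strict support $\Sigma$, and its variation of Hodge structure on $\Delta\setminus0$ has trivial monodromy. By Griffiths' extension theorem (see [Sch, §4]), this variation extends to a variation $\mathcal V$ on $\Delta$.

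The direct image $\nu_*\mathcal V$ is a polarizable Hodge module [S1, Théorème 5.3.1]. It has strict support $\Sigma$ and agrees with $H$ away from $0$. Such a module is determined functorially by its generic variation [S2, Theorem 3.21]. Thus $H\cong\nu_*\mathcal V$, compatibly with $T_s$. Consequently $\mathcal N$ is the filtered direct image of an eigenbundle $\mathcal V'\subset\mathcal V$.

Factor $\nu$ as its graph embedding followed by a projection. In the lowest filtration degree, the relative de Rham complex has only one nonzero term. By strictness of the direct image, the lowest Hodge piece of $\mathcal N$ is therefore
$$\nu_*\big(\omega_\Delta\otimes\nu^*\omega_{\mathbb C^N}^{-1}\otimes F_{\rm low}\mathcal V'\big)\cong(\nu_*\mathcal O_\Delta)^{\oplus b},\qquad b\ge1 .$$
Its minimal number of generators at $0$ is
$$b\cdot\dim_{\mathbb C}\mathcal O_{\Delta,0}/(z_1\circ\nu,\dots,z_N\circ\nu)=b\cdot\operatorname{mult}_0\Sigma .$$
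By Step 2 this number is $1$. Hence $\Sigma$ is smooth.

For general $x$ we now have $(\Sigma\cdot x)=1$, so (2.2) gives $\lambda^0=0$. Thus $\Gamma=0$, and (2.1) gives $\mu(f|_{x=0})=\mu_1$. ∎

## 4. Proof of Theorem A

We first prove a numerical criterion. Put $\mathcal C=V(F_{z_1},\dots,F_{z_N})$.

**Theorem 4.1.** *Let $N\ge3$ and $\dim\Sigma(f_0)=1$. Assume:*

*(i) Each branch $\Sigma_i$ of $\Sigma(f_0)$ equals $S_i\cap\{t=0\}$ as a set, for an irreducible surface germ $S_i\subset\mathcal C$ containing the $t$-axis. At a general point of $S_i$, the transversal Milnor number of $f_t$ equals the transversal Milnor number $\mu_i$ of $f_0$ along $\Sigma_i$.*

*(ii) The Euler characteristic of the Milnor fibre of $f_t$ at $0$ is constant.*

*Then $\operatorname{mult}_0f_t$ is constant for small $t$.*

Adding a high power of a linear form to $f_t$ need not give a $\mu$-constant family, because the multiplicity of the critical curve may jump. We use Theorem B to construct a nonlinear substitute for the linear form.

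*Proof.* **Step 1: a conservation law.** Choose $x=z_1$ general for $f_0$. Work in a region
$$|(z_2,\dots,z_N)|<\epsilon,\qquad |x|<\rho,\qquad |t|<\tau,\qquad\text{with }\tau\ll\rho\ll\epsilon\ll1 .$$
There the complete intersection $V(F_{z_2},\dots,F_{z_N})$ is finite over the $(x,t)$-bidisc. By (i), its cycle is $\mathcal G+\sum\mu_iS_i$ with $\mathcal G$ effective.

Intersect with $t=0$ and compare with (F2). This shows that the fibre $S_{i,0}$ is $\Sigma_i$ with multiplicity one, and that $\mathcal G_0=\Gamma$. Hence $\mathcal G\cap V(F_x)$ is finite over the $t$-disc.

Put $S=\bigcup S_i$. At each point $\xi$ of the fibre $S_t$, the critical locus of $f_t$ is $S_t$ and the polar curve is $\mathcal G_t$. Conservation of intersection numbers gives
$$\lambda^0(f_0,0)\ge\sum_{\xi\in S_t}\lambda^0(f_t,\xi).$$

Let $C_{i,t}$ be the normalization of $S_{i,t}$. The function $x$ makes it a branched cover of the disc, of degree $d_i=(\Sigma_i\cdot x)$. Over the circle $|x|=\rho/2$ this cover is connected, as it is for $t=0$. So $C_{i,t}$ is connected and $\chi(C_{i,t})\le1$. Its total ramification is $d_i-\chi(C_{i,t})$, by Riemann–Hurwitz. Substituting (2.2) on both sides of the inequality gives
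$$\beta(f_0,0)\ge\sum_{\xi\in S_t}\beta(f_t,\xi)+\sum_i\mu_i\big(1-\chi(C_{i,t})\big).\tag{4.1}$$

By (ii), $e(f_t)=e(f_0)$ at the origin. Every $S_{i,t}$ passes through the origin, so $\beta(f_t,0)\ge\beta(f_0,0)$. All terms on the right of (4.1) are nonnegative. Therefore each $C_{i,t}$ is a disc, and $\beta(f_t,\xi)=0$ for all $\xi\in S_t\setminus0$. By Theorem B, **the curve $S_t$ is smooth away from $0$.**

**Step 2: a function on $S$ vanishing exactly on the $t$-axis.** Let $\nu_i:\widetilde S_i\to S_i$ be the normalization. The fibre $t=0$ of $\widetilde S_i$ is generically reduced by Step 1. It is then reduced, because a normal surface is Cohen–Macaulay. The nearby fibres are the discs $C_{i,t}$. The central fibre thus has Milnor number zero, so it is smooth [BG]. Hence $\widetilde S_i\cong(\mathbb C^2,0)$, with coordinates $(s,t)$.

By Step 1, the map $\nu=\bigsqcup\nu_i$ is injective and immersive on every fibre, away from the preimage of the $t$-axis. Since it preserves $t$, it is an isomorphism over the complement of that axis. So the coherent sheaf $\nu_*\mathcal O/\mathcal O_S$ is killed by $(z_1,\dots,z_N)^a$ for some $a$.

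Let $g_i(s,t)$ be an equation of the curve $\nu_i^{-1}(t\text{-axis})$. By the Nullstellensatz, for large $j$ the tuple $(g_i^j)_i$ lies in $(z_1,\dots,z_N)^a\,\nu_*\mathcal O\subset\mathcal O_S$. Thus there is a holomorphic function $h(z,t)=h_t(z)$ with $h\circ\nu_i=g_i^j$ for all $i$.

On $S_t$, the function $h_t$ vanishes exactly at $0$. The number $(S_{i,t}\cdot h_t)$ counts the zeros of $g_i(\cdot,t)^j$ with multiplicity. Therefore
$$\lambda:=\sum_i\mu_i\,(S_{i,t}\cdot h_t)$$
is finite and independent of small $t$.

**Step 3: reduction to isolated singularities.** For general $c\ne0$, the germ $f_0+ch_0^2$ has an isolated critical point. Indeed, its critical points on $h_0=0$ lie in $\Sigma(f_0)\cap V(h_0)=\{0\}$. Any other singular point of its zero set makes $c$ a critical value of $-f_0/h_0^2$, which Sard's theorem lets us avoid. Rescale $h$ so that $c=1$. Then $f_t+h_t^2$ has an isolated critical point at $0$ for all $t$ in a small disc $T$.

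Put
$$\tilde f_t(z,y)=f_t(z)+(y-h_t(z))^2 .$$
Up to a change of coordinates this is a suspension of $f_t$, so it has the same invariant $e$ and the same transversal Milnor numbers. Its critical locus is the graph of $h_t$ over $\Sigma(f_t)$. Its restriction to $y=0$ has an isolated critical point. Applying (2.3) with the coordinate $y$ gives
$$\mu(\tilde f_t+y^K)=e(f_0)+K\lambda\qquad\text{for }K\ge K(t).\tag{4.2}$$

Since $T$ is uncountable, we can fix $K>\operatorname{mult}_0f_0$ such that (4.2) holds for $t=0$ and for uncountably many other $t$. The sets $\{t\in T:\mu(\tilde f_t+y^K)\ge m\}$ are analytic, so each is discrete or equal to $T$. It follows that (4.2) holds for all small $t$.

By the Morse lemma with parameters, $(y-w)^2+y^K=\tilde y^2+\varphi(w)$ for a new coordinate $\tilde y$, where $\varphi(w)=w^K+\cdots$. So $f_t+\varphi(h_t)$ is a family of isolated singularities with constant Milnor number. It is equimultiple by (F5). Since $K>\operatorname{mult}_0f_0\ge\operatorname{mult}_0f_t$, its multiplicity is that of $f_t$. ∎

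*Proof of Theorem A.* If $f_0$ has at most an isolated critical point, use (F4) and (F5). Otherwise (F4) gives condition (ii), and it remains to check (i).

In case (a), facts (F3) and (F4) show that the analytic set $\mathcal C\cap V(F)$ equals $\Phi(\Sigma(f_0)\times\mathbb C)$. Removing the $t$-axis leaves the disjoint connected topological $4$-manifolds $\Phi((\Sigma_i\setminus0)\times\mathbb C)$. Their closures are therefore the irreducible components of this set. Take them as the $S_i$. By (F4), they have the required transversal Milnor numbers.

In case (b), facts (F3) and (F4) show that each germ $\Sigma(f_t)$ is an irreducible curve with transversal Milnor number $\mu_1$. So some two-dimensional component $S_1$ of $\mathcal C$ contains the $t$-axis and has this generic transversal Milnor number. Its special fibre is a curve in the irreducible curve $\Sigma(f_0)$, hence equals it. ∎

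## 5. Injective germs $\mathbb C^2\to\mathbb C^3$

This section and the next are independent of Sections 3 and 4. For germs $g,h$ on $\mathbb C^2$, write $i(g,h)$ for their intersection number at $0$. We use Teissier's lemma [T]: if $g(0)=h(0)=0$, $g$ is reduced and $i(g,h)<\infty$, then
$$i\big(g,\operatorname{Jac}(g,h)\big)=\mu(g)+i(g,h)-1 .$$

### 5.1. The formula

Let $n=(p,q,r)$ be injective, with reduced image $X=V(f)$. If $X$ is normal, then $n$ is an isomorphism onto $X$ and hence an immersion. An isolated surface singularity in $\mathbb C^3$ is normal, so we may assume $\dim\Sigma(f)=1$.

Choose linear coordinates $(x,y,z)$ such that $f(0,y,z)$ is reduced and $f(0,0,z)\not\equiv0$. Then $(p,q)$ is finite and $V(x,f,f_z)=\{0\}$. With source coordinates $(u,v)$, put
$$J=p_uq_v-p_vq_u,\qquad G=f_z\circ n .$$
By injectivity, each of the conditions $J(w)\ne0$ and $G(w)\ne0$ says that $X$ is, near $n(w)$, the graph of a holomorphic function of $(x,y)$. So $V(J)=V(G)$ as sets.

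Call this curve $R$, with branches $R_i$, and let $\operatorname{ord}_i$ be the order on the normalization of $R_i$. The function $p$ vanishes identically on no $R_i$. In particular, $p$ has at most an isolated critical point.

Let $\mu_i\ge0$ be the Milnor number of the slice $X\cap\{x=\text{const}\}$ at a general point of $n(R_i)$. The curves $n(R_i)$ with $\mu_i>0$ are exactly the branches of $\Sigma(f)$.

Choose $(u,v)$ general, so that $\operatorname{ord}_ip_u\le\operatorname{ord}_ip_v$ for all $i$. Then $p_u$ vanishes identically on no $R_i$. The identity $dp=p_u\,du+p_v\,dv$ gives
$$\rho_i:=\operatorname{ord}_ip-\operatorname{ord}_ip_u-1\ge0 .$$

For a germ $g(u,v)$, put $\delta g=\dfrac{g(u,v)-g(u',v)}{u-u'}$. Define
$$\varepsilon=\dim_{\mathbb C}\mathbb C\{u,u',v\}/(\delta p,\delta q,\delta r).$$
By injectivity, these three functions have no common zero with $u\ne u'$. On $u=u'$, the first two are $p_u$ and $q_u$, whose common zeros lie in $V(p_u)\cap R\subset\{0\}$. So $\varepsilon$ is finite, and $\varepsilon=0$ exactly when $n_u(0)\ne0$.

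**Theorem 5.1.** $\quad\beta(f)+\varepsilon+\sum_i\mu_i\rho_i=0 .$

All the terms are nonnegative. Hence $\varepsilon=0$, and **$dn_0\ne0$**. We prove the formula by applying one reciprocity law on three surfaces.

### 5.2. Reciprocity

On a parametrized curve branch, the *symbol* of $g=g_0\tau^k+\cdots$ and $h=h_0\tau^l+\cdots$ is $g_0^l/h_0^k$. It does not depend on the parameter $\tau$.

Let $S$ be a germ of an effective two-dimensional cycle. Let $g,h$ be holomorphic germs that vanish identically on no component of $S$.

**Lemma 5.2.** *To each irreducible curve $C\subset|S|\cap V(gh)$ one can attach a nonzero meromorphic function $[g,h]_C$ on $C$, with the following properties.*

1. *We have $\sum_C\operatorname{ord}_C[g,h]_C=0$.*
2. *If $g\not\equiv0$ on $C$, then $[g,h]_C=g^j$, where $j$ is the multiplicity of $C$ in $S\cdot V(h)$.*
3. *Let $\ell$ be a holomorphic germ that is nonconstant on $C$, and let $\xi\in C\setminus0$ be near $0$. Then $[g,h]_C(\xi)$ is the product of the symbols of $g,h$ on the branches at $\xi$ of $S\cdot\{\ell=\ell(\xi)\}$, counted with multiplicity.*

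This is the classical reciprocity law for tame symbols, with signs omitted. We recall a proof.

*Proof.* First let $S$ be irreducible and normal. Put $[g,h]_C=(g^l/h^k)|_C$, where $k,l$ are the vanishing orders of $g,h$ along $C$.

Remove from the link of $S$ tubular neighbourhoods of the links of the curves $C$. Apply Stokes' theorem to the closed form $d\log g\wedge d\log h$. On the boundary torus of $C$, let $g$ and $h$ have winding numbers $(k,a)$ and $(l,b)$ along a meridian and a longitude. The integral over this torus is a fixed nonzero constant times $la-kb=\operatorname{ord}_C[g,h]_C$. This proves (1).

In general, normalize each component of $S$. Take the norms down to $C$ of the functions just defined, and multiply them using the multiplicities of the components. Norms preserve total order, so (1) persists. Property (2) is the projection formula. For (3), the level curve of $\ell$ on the normalization is smooth and transverse to the curves above $C$, and it parametrizes the branches of the slice. ∎

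### 5.3. Local expansions

Fix $w\in R_i\setminus0$ near $0$. The curve $\{p=p(w)\}$ is smooth at $w$ and transverse to $R_i$. It has the local coordinate $s=v-v(w)$. The map $n$ sends it bijectively onto the germ of the plane slice $X\cap\{x=p(w)\}$ at $n(w)$.

Put $\eta=y-q(w)$ and $\zeta=z-r(w)$. Along this curve, write
$$\eta=\alpha s^m+\cdots,\qquad G=Ls^k+\cdots .$$
Since $J=p_u\,d\eta/ds$ on the curve,
$$J=m\alpha\,p_u(w)\,s^{m-1}+\cdots .$$
In the plane slice,
$$f|_{\eta=0}=a\zeta^m+\cdots .$$
The same exponent $m$ occurs here because it is the intersection number of the branch with the line $\eta=0$.

The integers $m,k$ depend only on $i$. The coefficients $\alpha,L,a$ are nonzero meromorphic functions of $w\in R_i$. We omit their index $i$. Teissier's lemma in the slice gives
$$k=\mu_i+m-1.\tag{5.1}$$

We write $\doteq$ for equality up to a nonzero algebraic factor. A meromorphic function with only algebraic values is constant, so such factors do not affect orders.

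### 5.4. The source plane

Apply Lemma 5.2 to $S=\mathbb C^2$ and $(g,h)=(G,J)$, with $\ell=p$. Along $R_i$ the symbol is $L^{m-1}/(m\alpha p_u)^k$. Hence
$$\sum_i\operatorname{ord}_i\big(L^{m-1}\alpha^{-k}\big)=\sum_ik\operatorname{ord}_ip_u.\tag{I}$$

### 5.5. The polar surface

Apply Lemma 5.2 to the divisor $S$ of $f_z$ and $(g,h)=(f,f_y)$, with $\ell=x$. The curves involved are the components of $\Gamma$ and the curves $n(R_i)$. By property (2), the former contribute $(\Gamma\cdot f)$.

Consider a branch of $f_z=0$ in the slice at $n(w)$. On it write $\eta=\eta_0\tau^l+\cdots$ and $f=c\tau^j+\cdots$. Along this branch $df=f_y\,d\eta$, so
$$f_y=\frac{jc}{l\eta_0}\,\tau^{j-l}+\cdots .$$
The symbol of $f,f_y$ on the branch is therefore $\doteq\eta_0^j/c^l$.

The product of the values of $f$ at the $l$ points of the branch above a given $\eta$ is $\pm c^l\eta_0^{-j}\eta^j+\cdots$. So, up to an algebraic factor, the total symbol is the inverse of the leading coefficient of
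$$\Pi(\eta)=\prod_{f_z(\eta,\zeta)=0}f(\eta,\zeta).$$
Here the product is over the $m-1$ small roots $\zeta$, counted with multiplicity.

By Weierstrass preparation in the slice, $f=UW$ and $f_z=U_1W_1$. The polynomials $W,W_1$ are monic in $\zeta$, of degrees $m$ and $m-1$. The units satisfy $U(0)=a$ and $U_1(0)=ma$. By symmetry of the resultant,
$$\Pi(\eta)=\pm\prod_{W_1=0}U\cdot\prod_{W=0}\frac{f_z}{U_1}.$$
The product of $f_z$ over the $m$ roots of $W$ is $\pm L^m(\eta/\alpha)^k+\cdots$. Thus the leading coefficient of $\Pi$ is $\doteq a^{-1}L^m\alpha^{-k}$. Reciprocity gives
$$(\Gamma\cdot f)=\sum_i\operatorname{ord}_i\big(a^{-1}L^m\alpha^{-k}\big).\tag{II}$$

### 5.6. The double point surface of $(p,q)$

On $\mathbb C^2\times\mathbb C^2$, a prime denotes evaluation at the second point. Since $(p,q)$ is finite, the equations $p=p'$, $q=q'$ define a complete intersection surface. It contains the diagonal with multiplicity one. Let $S$ be its cycle minus the diagonal. Take $(g,h)=(r-r',\,v-v')$ and $\ell=p$.

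By injectivity, $r-r'$ vanishes on $S$ only along the diagonal copy of $R$. The function $v-v'$ vanishes there and on the complete intersection curve
$$B=V(\delta p,\delta q)\subset\{v=v'\},$$
which may be empty. This curve has no component in the diagonal. Since $r-r'=(u-u')\,\delta r$ on $B$, property (2) shows that $B$ contributes
$$\big(B\cdot(u-u')\big)+(B\cdot\delta r)=i(p_u,q_u)+\varepsilon .$$

At $(w,w)$, the slice of $S$ is the curve $\eta(s)=\eta(s')$ with the diagonal branch removed. It has $m-1$ smooth branches $s'=\omega s+\cdots$, where $\omega^m=1$ and $\omega\ne1$. On such a branch,
$$v-v'=(1-\omega)s+\cdots,\qquad r-r'=b_\omega s^{k_\omega}+\cdots .$$
The total symbol is therefore $\doteq\prod_\omega b_\omega$.

Differentiating $f=UW$ in $\zeta$ gives $G=U\prod_\omega(r-r')$ along the curve $\{p=p(w)\}$. Hence $L=a\prod_\omega b_\omega$. Reciprocity gives
$$i(p_u,q_u)+\varepsilon=\sum_i\operatorname{ord}_i(a/L).\tag{III}$$

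### 5.7. Proof of Theorem 5.1

Add (II) and (III), and use (I) and (5.1). The divisor of $J$ is $\sum(m-1)R_i$, so
$$(\Gamma\cdot f)+i(p_u,q_u)+\varepsilon=\sum_ik\operatorname{ord}_ip_u=\sum_i\mu_i\operatorname{ord}_ip_u+i(p_u,J).$$
Also $i(p_u,J)=i(p_u,p_vq_u)=\mu(p)+i(p_u,q_u)$. Therefore
$$(\Gamma\cdot f)=\mu(p)+\sum_i\mu_i\operatorname{ord}_ip_u-\varepsilon.\tag{5.2}$$

Teissier's lemma in the plane $x=0$, together with the projection formula for $n$, gives
$$i(p,G)=\mu(f|_{x=0})+i(p,q)-1 .$$
Teissier's lemma in the source gives $i(p,J)=\mu(p)+i(p,q)-1$. Subtracting and using (5.1), we get
$$\mu(f|_{x=0})=\mu(p)+\sum_i\mu_i\operatorname{ord}_ip,\tag{5.3}$$
an identity already found in [B1]. By (2.1), (5.2) and (5.3),
$$e(f)=-\varepsilon-\sum_i\mu_i(\rho_i+1).$$
This is the asserted formula. ∎

## 6. Proof of Theorem C

We first recall the structure of injective germs of corank one.

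**Lemma 6.1.** *An injective germ $(\mathbb C^d,0)\to(\mathbb C^{d+1},0)$ of corank one has, in suitable coordinates, the form*
$$n(t,s)=(t,q(t,s),r(t,s)),\qquad t\in\mathbb C^{d-1},\qquad q(t,0)=r(t,0)=0 .$$
*The plane branches $s\mapsto(q,r)$ are equisingular, of some multiplicity $m\ge2$. The vector $(q_s,r_s)$ is $s^{m-1}$ times a nowhere vanishing vector.*

*Proof.* The rank hypothesis gives the form $(t,q,r)$. Let $X_t$ be the image of the slice with parameter $t$, taken in a Milnor ball of the reduced branch $X_0$. By injectivity, $X_t$ is homeomorphic to a disc.

Smoothing its singular points gives the Milnor fibre of $X_0$. Comparing Euler characteristics yields $\sum_{\xi\in X_t}\mu(X_t,\xi)=\mu(X_0,0)$. The non-splitting theorem of Gabrielov, Lazzeri and Lê [L2] says that this equality forces $X_t$ to have exactly one singular point.

The critical set of $n$ therefore maps bijectively onto $t$-space, so it is the graph of a holomorphic function. Translate it to $s=0$, and translate its image to $q=r=0$. The resulting $\mu$-constant family of plane curves is equisingular [LR]. In particular it is equimultiple, which gives the last assertion. ∎

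It remains to prove the rank bound. We use induction on $d$. The case $d=1$ is trivial, and $d=2$ was proved in Section 5. Let $d\ge3$, and suppose that $n$ has corank at least two at $0$.

**Step 1: the corank is at most one away from $0$.** Suppose that the analytic set where the corank is at least two has positive dimension. The injective map $n$ is generically immersive on it, so it contains a point $w$ with $dn_w\ne0$. In suitable coordinates centred at $w$ and $n(w)$, we can write $n=(w_1,n'(w_1,w'))$. Then $n'(0,\cdot)$ is an injective germ $\mathbb C^{d-1}\to\mathbb C^d$ of corank at least two. This contradicts the induction hypothesis.

**Step 2: extending the kernel.** The locus where a $(d+1)\times d$ holomorphic matrix has rank less than $d$ is empty or has codimension at most two at each of its points. So the critical set $D$ of $n$ is larger than $\{0\}$.

By Step 1 and Lemma 6.1, $D$ is a hypersurface that is smooth away from $0$. Since $d\ge3$, the set $D\setminus0$ is connected. Hence the integer $m$ of Lemma 6.1 is constant on it. Let $h$ be a reduced equation of $D$. Away from $0$, the maximal minors of $dn$ generate the ideal $(h^{m-1})$.

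Put $\mathcal A=\mathcal O/(h^{m-1})$. Near a point of $D\setminus0$, use the coordinates of Lemma 6.1. The kernel of $dn:\mathcal A^d\to\mathcal A^{d+1}$ is freely generated by $\partial_s$, and $\partial_sh$ is a unit. So this kernel has a unique local section $\xi$ with $dh(\xi)=1$.

By uniqueness, these sections glue over $D\setminus0$. The ring $\mathcal A_0$ is Cohen–Macaulay of dimension $d-1\ge2$, so sections of $\mathcal A$ extend uniquely across $0$. Lifting the extension of $\xi$ gives a holomorphic vector field with
$$dh(\xi)\equiv1\pmod{h^{m-1}},\qquad dn(\xi)=h^{m-1}\theta,$$
where $\theta$ is holomorphic with values in $\mathbb C^{d+1}$. In particular, $\xi(0)\ne0$.

**Step 3: conclusion.** Complete $\xi$ to a frame $\xi,\xi_2,\dots,\xi_d$ near $0$, and form the $(d+1)\times d$ matrix
$$Q=\big(\theta,\ dn(\xi_2),\dots,dn(\xi_d)\big).$$
Its maximal minors are those of $dn$ in this frame, divided by $h^{m-1}$. So $Q$ has rank $d$ away from $0$. Its degeneracy locus cannot be the single point $0$, which has codimension $d\ge3$. Thus $Q(0)$ has rank $d$.

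It follows that $dn_0(\xi_2),\dots,dn_0(\xi_d)$ are independent, a contradiction. So $\operatorname{rank}dn_0\ge d-1$. If $n$ is an immersion, its image is smooth. Otherwise Lemma 6.1 describes the image. ∎
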